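# Partial smoothness of geodesics in the space of volume forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and He constructed weak geodesics in Donaldson's space of volume forms, and Chu proved that they are $C^{1,1}$. We prove that in dimensions at most four every such geodesic $\Phi$ is $C^\infty$ away from a compact null set of levels of $\Phi_t$. The smooth region carries all the volume that moves. In every dimension $n\ge2$ we show that interior singularities occur for an open set of endpoints, and that short geodesics are smooth away from the critical levels of their direction.

## 1. Introduction

Let $(X,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $\mathcal H=\{\phi\in C^\infty(X):1+\Delta\phi>0\}$. For $\phi_0,\phi_1\in\mathcal H$ put $\rho_i=1+\Delta\phi_i$ and $\psi=\phi_1-\phi_0$. Donaldson's geodesic equation [Do] is the case $\epsilon=0$ of
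$$\Phi_{tt}(1+\Delta\Phi)-|\nabla\Phi_t|^2=\epsilon\ \text{ on }X\times[0,1],\qquad \Phi(\cdot,i)=\phi_i\quad(i=0,1).$$

### Known results

* Chen and He [CH] found smooth solutions $\Phi^\epsilon:[0,1]\to\mathcal H$ for $\epsilon>0$. They bounded $\|\Phi^\epsilon\|_{C^1}$, $\Delta\Phi^\epsilon$, $\Phi^\epsilon_{tt}$ and $\nabla\Phi^\epsilon_t$ uniformly as $\epsilon\to0$. The uniform limit $\Phi$ is the *weak geodesic*.
* Chu [Ch] proved that $\Phi\in C^{1,1}$. For $n=2$, where the equation is that of Kähler geodesics, this is due to Chu, Tosatti and Weinkove [CTW].
* For $n=2$, $\Phi$ need not be $C^2$ on $X\times[0,1]$ [LV, DL], and there are open sets of pairs not joined by a smooth geodesic in $\mathcal H$ [Da]. Xiao and Yao [XY] recently showed that $1+\Delta\Phi$ can vanish on an open set. A finite amount of extra regularity holds for nearby endpoints [CFH].

To my knowledge, $C^{1,1}$ is the best regularity known for arbitrary endpoints, even on surfaces.

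### New results

Let $A$ be the set of $x\in X$ for which $t\mapsto\Phi(x,t)$ is affine. It consists of critical points of $\psi$ (Lemma 2.1).

**Theorem A.** *Let $n\le4$, and let $\phi_0,\phi_1\in\mathcal H$ be arbitrary. There is a compact Lebesgue-null set $S\subset\mathbb R$ such that the relatively open set $\mathcal R=\{\Phi_t\notin S\}\subset X\times[0,1]$ has the following properties.*

1. *$\Phi$ is $C^\infty$ on $\mathcal R$, up to $t=0,1$. On $\mathcal R$ we have $\Phi_{tt}>0$, and $1+\Delta\Phi>0$ outside a relatively closed null set.*
2. *For every $t$, we have $1+\Delta\Phi(\cdot,t)=\rho_0\mathbf 1_A$ almost everywhere on $\{x:(x,t)\notin\mathcal R\}$.*

*Moreover, $\Phi$ is $C^\infty$ on an open dense subset of $X\times[0,1]$.*

In particular, suppose that the critical set of $\psi$ is null, as it is when $\psi$ is Morse. Then every volume form along the geodesic gives full mass to an open set on which it is smooth.

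The exceptional levels cannot be removed, even in the interior and even for generic endpoints.

**Theorem B.** *Let $n\ge2$ and $k=\max(2,\lceil n/2\rceil)$. There is a nonempty $C^\infty$-open set $\mathcal U\subset\mathcal H\times\mathcal H$ such that, for each pair in $\mathcal U$, $\Phi$ fails to be $C^k$ near every point of some smooth hypersurface in $X\times(0,1)$. If $n\le4$, then $k=2$ and $\mathcal U$ is dense for the uniform norm.*

**Theorem C.** *Let $n\ge2$, $\phi_0\in\mathcal H$ and $h\in C^\infty(X)$. Let $\mathcal C$ be a compact set of regular values of $h$. For all small $\sigma>0$, the geodesic from $\phi_0$ to $\phi_0+\sigma h$ is $C^\infty$ near $h^{-1}(\mathcal C)\times[0,1]$.*

Donaldson reformulated smoothness of geodesics as the question whether the solutions $u_z$ of a family of obstacle problems depend smoothly on $z$ off their contact sets [Do, Question 2]. Our proofs show that the answer is no in general, and yes off a compact null set of $z$ when $n\le4$. I do not prove Theorem A for $n\ge5$. The only missing step there is that $S$ is null.

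### Method and credit

The Legendre transform used here comes from [Do]; see also [DR]. Ross and Witt Nyström [RW] related changes in the topology of free boundaries to singularities of Monge–Ampère solutions.

That $S$ is null is a form of Schaeffer's conjecture. For the Euclidean equation $\Delta w=\mathbf 1_{\{w>0\}}$ it is due to Monneau [Mo] for $n=2$, and to Figalli, Ros-Oton and Serra [FRS] for $n\le4$. The preprint [Ki] treats $n=5$. We need an arbitrary metric and right-hand side, and we prove this version in Sections 4 and 5.

The proof follows the scheme of [FS, FRS, FZ]: a truncated frequency, a corrected ansatz, quotients of moments, and dimension reduction. It also uses ideas from [GL] and [FSa]. Two things make it short. We compare $w$ with nonnegative models in Fermi coordinates, and the bound on $\Phi_{tt}$ supplies a strong monotonicity in $z$.

## 2. The family of obstacle problems

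The function $\Phi$ is convex in $t$. Put $\tau_i=\Phi_t(\cdot,i)$, which is Lipschitz, and
$$u_z(x)=\min_{0\le t\le1}\big(\Phi(x,t)-zt\big),\qquad w_z=\phi_0-u_z\ge0 .$$
Then $\Phi(x,t)=\max_z(u_z(x)+zt)$. Define
$$K_0(z)=\{u_z=\phi_0\}=\{\tau_0\ge z\},\qquad K_1(z)=\{u_z=\phi_1-z\}=\{\tau_1\le z\},$$
and $\Omega_z=\{\tau_0<z<\tau_1\}$. Reversing $t$ and $z$ interchanges $K_0$ and $K_1$.

**Lemma 2.1.**

(a) *The $u_z$ are uniformly $C^{1,1}$ for bounded $z$. The function $1+\Delta u_z$ vanishes on $\Omega_z$ and equals $\rho_i$ a.e. on $K_i(z)$.*

(b) *$u_z$ is the largest continuous function $u\le\min(\phi_0,\phi_1-z)$ with $1+\Delta u\ge0$. In particular it depends continuously on $(\phi_0,\phi_1,z)$ in the uniform norm.*

(c) *On $K_0(z)\cap K_1(z)$ we have $\psi=z$ and $d\psi=0$.*

(d) *There is $c>0$ such that, for $z<z'$,*
$$w_{z'}-w_z\ge c\,(z'-z)\sqrt{w_z}\quad\text{on }X\setminus K_1(z).\tag{2.1}$$

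*Proof.* (a) Define $u^\epsilon_z$ from $\Phi^\epsilon$ in the same way. Since $\Phi^\epsilon_{tt}>0$, the minimizing $t$ is Lipschitz in $x$, so $u_z^\epsilon\in C^{1,1}$. Where this $t$ lies in $(0,1)$, differentiation gives
$$1+\Delta u^\epsilon=\epsilon/\Phi^\epsilon_{tt}=-\epsilon\,\partial_z^2u^\epsilon .$$
Elsewhere $1+\Delta u^\epsilon$ equals $\rho_0$ or $\rho_1$ a.e. Both $\Phi^\epsilon$ and $\Phi^\epsilon_t$ converge uniformly. Passing to the limit in distributions and using continuity in $z$, we get $1+\Delta u_z\ge0$, with equality on $\Omega_z$.

As a minimum of uniformly $C^{1,1}$ functions, $u_z$ satisfies $\nabla^2u_z\le Cg$. Together with $\Delta u_z\ge-1$ this bounds the Hessian. On $K_i(z)$ the Hessians of $u_z$ and $\phi_i$ agree a.e.

(b) The difference $u-u_z$ is subharmonic on $\Omega_z$ and nonpositive on the complement, which is nonempty by (a).

(c) At such a point both $\phi_0$ and $\phi_1-z$ touch the $C^1$ function $u_z$ from above.

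(d) We may assume $x\in\Omega_z$. Let $t$ be a minimizer, so that $\Phi_t(x,t)=z$. Then $w_z(x)\le\frac12t^2\sup\Phi_{tt}$, while $w_{z'}(x)-w_z(x)\ge(z'-z)t$. ∎

Thus on $X\setminus K_1(z)$ the function $w=w_z$ solves
$$\Delta w=f\,\mathbf 1_{\{w>0\}},\qquad w\ge0,\tag{2.2}$$
with $f=\rho_0$. We use three classical facts about (2.2), valid for any smooth metric and smooth $f>0$.

**(O1)** If $x\in\overline{\{w>0\}}$, then $\sup_{B_r(x)}w\ge cr^2$ for small $r$. The constants depend only on $g$ and $f$.

**(O2)** At $x\in\partial\{w>0\}$, the functions $r^{-2}w(\exp_x r\xi)$ converge in $C^1_{loc}$ as $r\to0$. Either the limit is $\frac12f(x)(\xi\cdot\nu)_+^2$ with $|\nu|=1$, and $x$ is called *regular*, or it is a quadratic form $p\ge0$ with Laplacian $f(x)$, and $x$ is called *singular*.

**(O3)** Let $x$ be regular for $w$. Let $w_j\to w$ uniformly, where $w_j$ solves (2.2) for data $(g_j,f_j)\to(g,f)$ in $C^\infty$. In a fixed coordinate neighbourhood of $x$, the sets $\{w>0\}$ and, for large $j$, $\{w_j>0\}$ are the regions above the graphs of smooth functions $\gamma$ and $\gamma_j$. These graphs consist of regular points, and $\gamma_j\to\gamma$ in $C^\infty$.

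For (O1) and (O2) see [FGS]. Statement (O3) is the theorem of Caffarelli and Kinderlehrer–Nirenberg [Ca, KN] with its usual a priori estimates. After one fixed rescaling all $w_j$ are close to a half-space solution. This gives uniform Lipschitz, then $C^{1,\alpha}$, then $C^k$ bounds for the graphs. See [RT, DS] for the last two steps with variable coefficients.

Call $z$ a **regular level** if $K_0(z)\cap K_1(z)=\emptyset$ and all points of $\partial K_0(z)$ and $\partial K_1(z)$ are regular. **Let $S$ be the set of all other levels.** By Lemma 2.1(b), $S\subset[\min\psi,\max\psi]$.

**Lemma 2.2.** *Regularity is an open condition on $(\phi_0,\phi_1,z)\in\mathcal H^2\times\mathbb R$. On this open set, $\partial K_i(z)$ varies continuously in the $C^\infty$ topology. In particular $S$ is compact.*

*Proof.* By Lemma 2.1(b), the perturbed sets $K_i$ lie in small neighbourhoods of the original ones. By (O1), they contain any given compact subsets of the original interiors. Cover the original boundaries by finitely many neighbourhoods from (O3). ∎

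## 3. Smoothness on regular levels

**Proposition 3.1.** *Part 1 of Theorem A holds for this set $S$ in every dimension.*

For related stability results in Euclidean space see [Sc, SS].

*Proof.* Let $z$ be regular. An interior point of $K_0(z)$ lies in $K_0(z')$ for all nearby $z'$, by (O1), so $\tau_0>z$ there. The same argument applies to $K_1$. Hence
$$\{\tau_0\le z\le\tau_1\}=\overline{\Omega_z}.\tag{3.1}$$

Fix a regular level $z_0$ with $\Omega_{z_0}\neq\emptyset$, and a small open interval $I\ni z_0$. Let $s$ be the signed distance to $\partial\Omega_{z_0}$, positive inside. For $z\in I$ we have $\partial\Omega_z=\{s=\gamma_z\}$, where $z\mapsto\gamma_z\in C^\infty(\partial\Omega_{z_0})$ is continuous. Schauder estimates bound $u_z$ in every $C^k(\overline{\Omega_z})$.

On $\partial K_0(z)$, with unit normal $\nu$, the Hessian of $w_z|_{\overline{\Omega_z}}$ is $\rho_0\,\nu\otimes\nu$. So $w_z\le C|\nabla w_z|^2$ nearby. Let $\theta(\cdot,z)$ be the harmonic function on $\Omega_z$ equal to $i$ on $\partial K_i(z)$.

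Let $z<z'$ both tend to $\bar z\in I$, and put $\delta=z'-z$. The function $V=u_z-u_{z'}$ is harmonic on $\Omega_z\cap\Omega_{z'}$, whose boundary is $\partial K_0(z)\cup\partial K_1(z')$. It is bounded there in every $C^k$, and $0\le V\le\delta$. Interpolation gives $|\nabla V|\le C\delta^{3/4}$.

On $\partial K_0(z)$ we have $V=w_{z'}$ and $\nabla V=\nabla w_{z'}$, so $V=O(\delta^{3/2})$ there. Symmetrically, $V=\delta+O(\delta^{3/2})$ on $\partial K_1(z')$. By interpolation on the boundary, these errors are $o(\delta)$ in every $C^k$. Thus $V/\delta\to\theta(\cdot,\bar z)$ smoothly up to the boundary. In particular $\partial_zu_z=-\theta$ on $\overline{\Omega_z}$.

On $\partial K_0(z)$ we also have
$$\partial_sV=\partial_sw_{z'}=(\gamma_z-\gamma_{z'})\big(\rho_0\langle\partial_s,\nu\rangle^2+o(1)\big),$$
and similarly on $\partial K_1(z')$. Therefore
$$\partial_z\gamma_z=-\frac{\partial_s\theta}{\rho_i\langle\partial_s,\nu\rangle^2}\quad\text{on }\partial K_i(z).$$
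The right side is a smooth function of $\gamma_z$, as a map $C^{k+1,\alpha}\to C^{k,\alpha}$, for each $k\ge1$. To see this, pull the Dirichlet problem back to $\Omega_{z_0}$ and use that inversion of operators is smooth. Since $z\mapsto\gamma_z$ is continuous into every $C^{k,\alpha}$, induction shows that it is smooth. Hence $u$ and $\theta$ are smooth on the manifold with boundary $\{(x,z):z\in I,\ x\in\overline{\Omega_z}\}$.

Since $u_z(x)$ is differentiable in $z$, the minimizing $t$ is unique and equals $\theta(x,z)$. By (3.1), the map $(x,z)\mapsto(x,\theta)$ is a bijection from this manifold onto $\{\Phi_t\in I\}$, and it preserves boundaries. Its inverse $(x,t)\mapsto(x,\Phi_t)$ is Lipschitz, so $\partial_z\theta>0$ and the map is a diffeomorphism. Thus $\Phi_t$ and $\Phi=u_{\Phi_t}+t\Phi_t$ are smooth on $\{\Phi_t\in I\}$.

Differentiating $\Phi_t(x,\theta)=z$ and $\nabla\Phi(x,\theta)=\nabla u_z$ gives
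$$\Phi_{tt}=1/\partial_z\theta>0,\qquad 1+\Delta\Phi=\Phi_{tt}|\nabla\theta|^2 .$$
On $\Omega_z$ the minimizer satisfies $0<\theta<1$, so $\theta(\cdot,z)$ is nonconstant on each component. By unique continuation its critical set is null. ∎

## 4. Analysis at one singular point

Sections 4 and 5 prove the following.

**Theorem 4.1.** *If $n\le4$, then $S$ is null.*

Taking the product of $X$ with a flat torus does not change $S$, by Lemma 2.1(b). So we assume $n=4$.

Write $\tau=\tau_0$. Let $\Sigma$ be the set of $x\notin A$ that are singular free boundary points of $w_{\tau(x)}$. Note that $\tau=z$ on $\partial K_0(z)$. By Lemma 2.1(c), Sard's theorem for $\psi$, and symmetry, it suffices to prove that $\tau(\Sigma)$ is null.

In this section we fix $x\in\Sigma$ and put $w=w_{\tau(x)}$, $f=\rho_0$ and $K=\{w=0\}$. Let $p$ be the quadratic form in (O2), and let $m=\dim\ker p\le3$. All radii are small.

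### 4.1. Models and frequency

Let $Y\ni x$ be a germ of a smooth $m$-dimensional submanifold tangent to $\ker p$. Take Fermi coordinates $\xi=(\xi',\xi'')\in\mathbb R^m\times\mathbb R^{4-m}$ centred at $x$. Thus $g_{ij}(0)=\delta_{ij}$, $Y$ becomes $L=\{\xi''=0\}$, and the $\xi''$ directions are normal to $Y$ along $Y$. Write $r=|\xi|$, $B_r$ for coordinate balls, and $\Delta_0$ for the Euclidean Laplacian.

A **model** is such a $Y$ together with a smooth function $P$ satisfying
$$P=0\ \text{ and }\ dP=0\ \text{ along }Y,\qquad P=p+O(r^3),\qquad e:=f-\Delta P=O(r^4).$$
It follows that $P\asymp|\xi''|^2$. Every $Y$ carries a model. Indeed, $Q\mapsto\Delta_0(\xi_4^2Q)$ is a bijection on homogeneous polynomials of each degree, so we can correct $p$ one degree at a time.

Put $v=w-P$ and $\mu=f\mathbf 1_K$. Then
$$\Delta v=-\mu+e,\qquad v=-P\ \text{ and }\ dv=-dP\ \text{ on }K.\tag{4.1}$$
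In particular $\Delta v^\pm\ge-|e|$.

The Lipschitz vector field $Z=r\nabla r/|\nabla r|^2$ satisfies $\nabla Z=\mathrm{Id}+O(r)$. The smooth field $r\nabla r=g^{ij}\xi_j\partial_i$ equals $\xi_i\partial_i+O(r^2)$ and is tangent to $L$. Consequently
$$ZP=(2+O(r))P.\tag{4.2}$$

Using Riemannian measures, define
$$H=r^{-3}\!\int_{\partial B_r}\! v^2|\nabla r|+r^{10},\qquad I=r^{-3}\!\int_{\partial B_r}\! v\,Zv\,|\nabla r|+5r^{10},$$
$$J=r^{-3}\!\int_{\partial B_r}\!(Zv)^2|\nabla r|+25r^{10},\qquad D=r^{-2}\!\int_{B_r}|\nabla v|^2+5r^{10},\qquad F=r^{-2}\!\int_{B_r}P\mu\ge0 .$$
Set $N=D/H$, $a(r)=\sqrt{H(r)}$ and $v_r(\xi)=v(r\xi)/a(r)$.

**Lemma 4.2.** *The limit $\lambda=N(0+)$ exists and lies in $[2,5]$. Moreover:*

(i) *$a(r)=o(r^2)$, and $a(Rr)/a(r)\to R^\lambda$ for each $R>0$. For $s\le r$ we have $s^{-\lambda}a(s)\le Cr^{-\lambda}a(r)$.*

(ii) *$\sup_{B_r}|v|\le Ca(r)$ and $\int_{B_r}\mu\le Cr^2a(r)$. On $K\cap B_r$ we have $|\xi''|^2\le Ca(r)$.*

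(iii) *If $\lambda<5$, the $v_r$ are bounded in $H^1_{loc}(\mathbb R^4)$. Every weak limit $q$ as $r\to0$, called a **blow-up**, is $\lambda$-homogeneous with $\|q\|_{L^2(\mathbb S^3)}=1$. It is superharmonic, and it is harmonic off $L$, where the convergence is locally uniform. If $m=3$, its trace on $L$ is nonnegative.*

*Proof.* By the Poincaré inequality and $H\ge r^{10}$,
$$r^{-2}\int_{B_r}|e|\,(|v|+r|\nabla v|)\le Cr^6(D+H)^{1/2}\le Cr(D+H).$$
Apply the divergence theorem to $v\nabla v$, to $v^2\nabla r$, and to $|\nabla v|^2Z-2(Zv)\nabla v$. With (4.1) and (4.2) this gives
$$\begin{aligned}I&=D+F+O(r)(D+H),\\ rH'&=2I+O(r)H,\\ rD'&=2J-4F+O(r)(D+H+F).\end{aligned}\tag{4.3}$$
Also $I^2\le HJ$ by Cauchy–Schwarz.

*Step 1: $N\ge2-Cr$.* Let $W=r^{-4}(D-2H)$, $G=r^{-4}H$ and $G^*(r)=\sup_{s\le r}G(s)$. By (O2), all three tend to $0$ with $r$. By (4.3),
$$r^5W'=2(J-4I+4H)+O(r)(D+H+F)\ge-Cr(D+H+F),$$
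$$D+H+F\le rH'+3H=r^4(rG'+7G).$$
Integration gives $W\ge-CrG^*$. Using (4.3) again,
$$rG'\ge2W-Cr(W+3G)\ge-CrG^* .$$
Hence $G^*(r)\le G(r)+CrG^*(r)$, so $G^*\le2G$. Thus $W\ge-CrG$, which is the claim.

*Step 2: almost monotonicity.* Put $\hat F=F/H$ and $\Theta=(HJ-I^2)/H^2\ge0$. By (4.3) and Step 1,
$$\begin{aligned}rN'&=2\Theta+2\hat F(N+\hat F-2)+O(r)(1+N)(1+N+\hat F)\\ &\ge2\Theta+\hat F^2-Cr(1+N)^2.\end{aligned}$$
So $\arctan N+Cr$ is nondecreasing, and $\lambda\in[2,\infty]$ exists. We also have
$$rH'/H=2N+2\hat F+O(r)(1+N).\tag{4.4}$$
Since $H\ge r^{10}$, this forces $\lambda\le5$. It follows that
$$N\ge\lambda-Cr,\qquad \int_0(\Theta+\hat F^2)\,\frac{dr}r<\infty .$$
Integrating (4.4) now proves (i).

*Step 3.* The local maximum principle for $v^\pm$ gives the first bound in (ii). Testing (4.1) with a cutoff gives the second. The third follows from $P=-v$ on $K$.

For (iii), the $H^1$ bound follows from (i) and the bound on $N$. If $\lambda<5$, then (i) gives $r^5/a(r)\to0$, which yields the normalization. The quantity
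$$(J-2\lambda I+\lambda^2H)/H=\Theta+(I/H-\lambda)^2$$
has integral tending to $0$ over $[r/R,Rr]$ with respect to $ds/s$. Hence $\xi\cdot\nabla q=\lambda q$. The remaining assertions follow from (4.1), from (ii), and from $v=w\ge0$ on $L$. ∎

When $m=3$, the words "even" and "odd" refer to reflection in $L=\{\xi_4=0\}$.

**Lemma 4.3.** *Let $\lambda<5$ and let $q$ be a blow-up. If $m=2$, then $q$ is a harmonic polynomial. If $m=3$, then:*

* *the odd part of $q$ is a harmonic polynomial;*
* *$\lambda\notin(2,3)$;*
* *$q$ is harmonic if $\lambda=2$, and $q|_L=0$ if $\lambda=3$.*

*Proof.* If $m=2$, then $L$ has zero capacity and is removable. Let $m=3$. The measure $\Delta_0q$ is supported on $L$, hence even, which gives the first assertion.

For the others we follow [FSa]. Average $q$ over the linear isometries preserving $L$. On $\{\xi_4>0\}$ the average equals $c\,r^\lambda\sin((\lambda+1)\alpha)/\sin\alpha$, where $\alpha$ is the angle to the $\xi_4$-axis. Its value and its $\xi_4$-derivative on $L\cap\mathbb S^3$ are
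$$c\cos(\lambda\pi/2)\ge0\qquad\text{and}\qquad c(\lambda+1)\sin(\lambda\pi/2)\le0 .$$
Since $q|_L\ge0$ and $\Delta_0q\le0$, the first vanishes only if $q|_L=0$, and the second only if $\Delta_0q=0$. This settles $\lambda=2$ and $\lambda=3$. If $2<\lambda<3$, the two inequalities force $c=0$. Then $q$ is harmonic of nonintegral degree, which is impossible. ∎

### 4.2. Moments

Let $\langle\cdot,\cdot\rangle$ denote the inner product of $L^2(\mathbb S^3)$. For $m=3$, let $\mathcal V$ be the space of functions $Q(\xi)=T(\xi',|\xi_4|)$, where $T$ is an odd harmonic cubic form.

Let $Q$ be either a homogeneous harmonic polynomial of degree $k$, or an element of $\mathcal V$, in which case $k=3$. Let $Q^*=|\xi|^{-2k-2}Q$ be its Kelvin transform. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\chi_r=\chi(|\xi|/r)$ and $\zeta_r=r\partial_r\chi_r\ge0$. With Euclidean gradients, define
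$$b_Q(r)=\frac1{2k+2}\int(v\nabla Q^*-Q^*\nabla v)\cdot\nabla\chi_r\,d\xi .$$
By scaling,
$$b_Q(r)=r^{-k}a(r)\,\beta_Q(v_r),\tag{4.5}$$
where $\beta_Q$ is a bounded linear functional on $H^1(B_1)$. It satisfies $\beta_Q(q)=\langle q,Q\rangle$ for every $k$-homogeneous $q$.

Differentiate in $r$, integrate by parts, and test (4.1) with $\zeta_rQ^*$. This gives
$$(2k+2)\,rb_Q'=-\int\zeta_rQ^*\mu\,dg-\int\zeta_r\,v\,\Delta_0Q^*+O(r^{1-k}a).\tag{4.6}$$
The error comes from $e$ and from $g_{ij}-\delta_{ij}=O(r)$. The second integral vanishes when $Q$ is a harmonic polynomial.

**Lemma 4.4.** *Suppose $m\ge2$ and $\lambda=2$. Then $\langle q,Q\rangle\le0$ for every blow-up $q$ and every harmonic quadratic form $Q$ with $Q|_L\ge0$. Consequently $m=2$ and $q|_L\ne0$.*

*Proof.* By adding a small multiple of $|\xi'|^2-m\xi_4^2$, we may assume $Q>0$ on $L\setminus\{0\}$. By Lemma 4.2(ii), $Q\ge0$ on $K$ near $0$. So (4.6) gives $b_Q'\le Cr^{-2}a$. Since $b_Q(0+)=0$, Lemma 4.2(i) and (4.5) give $\beta_Q(v_r)\le Cr$. This proves the inequality.

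By Lemma 4.3, $q$ is itself a harmonic quadratic form. As $\langle q,q\rangle=1$, it cannot be nonnegative on $L$. This excludes both $q|_L=0$ and $m=3$. ∎

Thus for $m=3$ every model has $\lambda\ge3$, and $|\xi_4|\le Cr^{3/2}$ on $K\cap B_r$. If $Q$ vanishes on $L$, it follows that
$$\int\zeta_r|Q^*|\mu\,dg\le Cr^{1/2}\,r^{-k}a(r).\tag{4.7}$$

**Lemma 4.5.** *If $m=3$, there is a model for which either $\lambda>4$, or $3\le\lambda\le4$ and all blow-ups are even.*

*Proof.* Start with any model. If $3<\lambda<4$, its blow-ups are even by Lemma 4.3. Suppose $\lambda=k\in\{3,4\}$, and let $Q$ range over odd harmonic forms of degree $k$. By (4.6), (4.7) and Lemma 4.2(i), the limit $b_Q(0+)$ exists and
$$|b_Q(r)-b_Q(0+)|\le Cr^{1/2}r^{-k}a(r).$$
If all these limits vanish, then (4.5) shows that all blow-ups are even.

Otherwise $b_Q(0+)=\langle T,Q\rangle$ for an odd harmonic form $T=\xi_4T_1$ of degree $k$. This $T$ is the odd part of every weak limit of $r^{-k}v(r\,\cdot)$. Take a model $\tilde P$ on
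$$\tilde Y=\{\xi_4=-T_1(\xi',0)/f(0)\}.$$
We claim that $U=\tilde P-P-T$ is $O(r^{k+1})$. We have $\Delta U=O(r^{k-1})$. On $\tilde Y$ we have $U=O(r^{2k-2})=O(r^{k+1})$, and
$$\partial_4U=-f(0)\xi_4-T_1(\xi',0)+O(r^k)=O(r^k).$$
A lowest nonzero Taylor term of $U$ of degree at most $k$ would therefore be harmonic with zero Cauchy data on $L$. This is impossible, which proves the claim.

Thus $w-\tilde P=v-T+O(r^{k+1})=O(r^k)$, so the new frequency is at least $k$. Choose the new Fermi coordinates to agree with the old ones to first order. Then all weak limits of $r^{-k}(w-\tilde P)(r\,\cdot)$ are even. So if the new frequency equals $k$, the new limits $b_Q(0+)$ vanish and the new blow-ups are even. At most two replacements are needed. ∎

**Lemma 4.6.** *If $m=3$, $\lambda=3$ and all blow-ups are even, then the blow-up is unique.*

*Proof.* For $Q\in\mathcal V$ let $A_Q(\xi')=-\partial_4Q(\xi',0+)$. This is a quadratic form, and $\Delta_0Q$ is the measure $-2A_Q\,d\xi'$ on $L$. By Lemma 4.3, every blow-up $q$ lies in $\mathcal V$, and $A_q\ge0$.

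Define $b(r)\in\mathcal V$ by $\langle b(r),Q\rangle=b_Q(r)$, and let $\hat b=b/|b|$. By (4.5), $|b|\sim r^{-3}a$, and $\hat b(r_j)\to q$ whenever $v_{r_j}\rightharpoonup q$. It suffices to show that $\hat b$ converges.

Let $\omega_r\ge0$ be the radial projection to $L\cap\mathbb S^3$ of the measure $\frac14\zeta_rw|\xi'|^{-6}d\xi'$. By (4.6) and (4.7),
$$\langle rb',Q\rangle=\int A_Q\,d\omega_r+O(r^{1/2})|b||Q|.\tag{4.8}$$

*Claim: $A_{\hat b(r)}\to0$ uniformly on the support of $\omega_r$.*

Suppose not. Then there are $r_j\to0$ with $v_{r_j}\rightharpoonup q$, and points $y_j\to y$ in $L$, such that $w(r_jy_j)>0$ and $A_q(y)>0$. Near $y$ we have $q\le-c|\xi_4|$. There $v_{r_j}^+\to0$ in $L^2$, hence locally uniformly by the local maximum principle. Together with the locally uniform convergence off $L$, this gives $v_{r_j}\le q+o(1)$ near $y$.

Consider $\Psi=|\xi'-y_j|^2-4\xi_4^2$ on $B_\sigma(y_j)$, where $\sigma<c/5$ is small and fixed. For large $j$ the following hold.

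* On the boundary, $\Psi-q\ge\sigma^2$, so $v_{r_j}\le\Psi$.
* On the rescaled set $K$, we have $v_{r_j}=-P(r_j\xi)/a(r_j)\le-4\xi_4^2\le\Psi$, because $a=o(r^2)$.
* Elsewhere, the Laplacian of $v_{r_j}-\Psi$ in the rescaled metric is $2+o(1)>0$.

By the maximum principle, $v_{r_j}(y_j)\le0$. This contradicts $w(r_jy_j)>0$ and proves the claim.

Now take $Q_0=|\xi_4|(\xi_4^2-|\xi'|^2)\in\mathcal V$, for which $A_{Q_0}=|\xi'|^2$. Write $|\omega_r|$ for the total mass. By (4.8) and the claim,
$$r\frac d{dr}\langle\hat b,Q_0\rangle=\frac{\langle rb',Q_0\rangle-\langle\hat b,Q_0\rangle\langle rb',\hat b\rangle}{|b|}=(1+o(1))\frac{|\omega_r|}{|b|}+O(r^{1/2}).$$
Since $\langle\hat b,Q_0\rangle$ is bounded, $\int_0|\omega_r|\,|b|^{-1}\,dr/r<\infty$. By (4.8), $\int_0|\hat b'|\,dr<\infty$. ∎

## 5. Comparing singular points

Choose a model $(Y_x,P_x)$ at each $x\in\Sigma$, using Lemma 4.5 when $m=3$. Write $w^x=w_{\tau(x)}$, and let $v_x,e_x,a_x,\lambda_x$ be the associated objects.

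Call $E\subset\Sigma$ **uniform** if $m$ is constant on $E$ and the following hold on $B_{r_0}$, with $r_0$ and all constants independent of $x\in E$.

* The Fermi chart and its inverse are bounded in $C^3$, and $\overline{B_{r_0}}$ misses $K_1(\tau(x))$.
* $P_x\asymp|\xi''|^2$ and $e_x=O(r^4)$.
* $a_x(2r)\le Ca_x(r)$ and $\sup_{B_r}|v_x|\le Ca_x(r)\le C'r^{\lambda_x}$.
* $w^x\ge c|\xi|^2$ on the cone $\Gamma=\{|\xi''|\ge|\xi|/100,\ |\xi|\le r_0\}$.

Each point satisfies these conditions with some constants, so $\Sigma$ is a countable union of uniform sets. We freely subdivide sets into countably many pieces.

**Lemma 5.1.** *Let $E$ be uniform, let $x,y\in E$, and let $d(x,y)\le r$ with $r$ small. Put $\alpha=a_x(r)+a_y(r)$. Then*
$$|P_y-P_x|+|w^y-w^x|\le C\alpha$$
*within distance $2r$ of $x$, and $|\tau(x)-\tau(y)|\le C\alpha/r$. If $m=2$, then also $|\tau(x)-\tau(y)|\le C\alpha/r^{1/2}$.*

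*Proof.* By symmetry it suffices to assume $\delta=\tau(y)-\tau(x)\ge0$ and to prove the first bound within distance $3r$. Let
$$T=P_y-P_x=(w^y-w^x)-v_y+v_x .$$
Within distance $6r$ of $x$ we have $T\ge-C\alpha$ and $r^2|\Delta T|\le Cr^6\le Cr\alpha$. Also $T(y)=-P_x(y)\le0$. Harnack's inequality gives $|T|\le C\alpha$ within distance $3r$, and the bound on $w^y-w^x$ follows.

At the point $\xi=(0,0,0,r)$, inequality (2.1) gives $c\delta r\le w^y-w^x\le C\alpha$.

Now let $m=2$, and put $\Psi=|\xi''|^{1/2}-\frac1{10}|\xi|^{1/2}$. This function vanishes on the lateral boundary of $\Gamma$. In $\Gamma$,
$$\Delta\Psi=\tfrac14|\xi''|^{-3/2}-\tfrac18|\xi|^{-3/2}+O(|\xi|^{-1/2})>0,$$
after decreasing $r_0$. By Lemma 2.1(a), the function $w^y-w^x\ge0$ is superharmonic inside $\Gamma$. By (2.1), it is at least $c\delta$ on $\Gamma\cap\partial B_{r_0}$. Hence $w^y-w^x\ge c\delta\Psi$ on $\Gamma$, which gives $c\delta r^{1/2}\le C\alpha$. ∎

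We use two standard covering facts. Let $\varepsilon$ be small. Suppose that for each $x\in E$ and all sufficiently small $r$, the set $E\cap B_r(x)$ lies within $\varepsilon r$ of a $d$-plane through $x$.

**(C1)** Then $\dim_HE\le d+C/|\log\varepsilon|$. This follows by repeatedly covering with $C\varepsilon^{-d}$ balls of radius $\varepsilon r$.

**(C2)** If the plane is independent of $r$, then $E$ is covered by countably many $d$-dimensional Lipschitz graphs [Ma, Lemma 15.13].

**Lemma 5.2.** *Let $E$ be uniform.*

(a) *$E$ is covered by countably many $m$-dimensional Lipschitz graphs.*

(b) *If $m=2$ and $\lambda=2$ on $E$, or if $m=3$ and $\lambda\le4$ on $E$, then $\dim_HE\le m-1$.*

(c) *If $m=3$ and $\lambda=3$ on $E$, then $E$ is covered by countably many $2$-dimensional Lipschitz graphs.*

*Proof.* (a) Given $\eta>0$, divide $E$ into countably many *$\eta$-pieces*. Each piece has a threshold radius, at most $\eta$, below which $a_x(r)\le\eta r^2$ for all its points $x$. For nearby $x,y$ in one piece, Lemma 5.1 gives $P_x(y)\le C\eta\,d(x,y)^2$. Hence $\operatorname{dist}(y,Y_x)\le C\sqrt\eta\,d(x,y)$, and (C2) applies.

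(b) Refine the $\eta$-pieces so that two more conditions hold. First, $\lambda$ oscillates by at most $\eta$ on each piece. Second, below the threshold radius, $(v_x)_r$ is within $\eta$ of some blow-up at $x$ in $L^2(B_{1/\eta})$.

Blow-ups are homogeneous and uniformly bounded in $H^1(B_1)$, so they form a precompact set in $L^2_{loc}$. Let $q$ lie in its closure.

* If $m=2$, then $q$ is a normalized harmonic quadratic form satisfying the inequality of Lemma 4.4. So $q|_L\ne0$. Put $\Pi(q)=\{y\in L:\partial_y(q|_L)=0\}$.
* If $m=3$, then $q$ is normalized, even, harmonic off $L$, and homogeneous of degree at least $3$. So it is not a function of $\xi_4$ alone. Put $\Pi(q)=\{y\in L:\partial_yq=0\}$.

In both cases $\dim\Pi(q)\le m-1$.

*Claim. Let $\eta_j\to0$. Let $x_j,y_j$ lie in one $\eta_j$-piece, with $d(x_j,y_j)\le r_j$ and $r_j$ below its threshold. Suppose that $(v_{x_j})_{r_j}\to q$ in $L^2_{loc}$, and that $y_j/r_j\to y$ in the chart at $x_j$. Then $y\in\Pi(q)$.*

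Rescale the chart at $x_j$ by $r_j$, put $\alpha_j=a_{x_j}(r_j)+a_{y_j}(r_j)$, and pass to subsequences. Apply Lemma 5.1 at the radii $Rr_j$, for each $R\ge1$. It shows that $(P_{y_j}-P_{x_j})/\alpha_j$ is locally bounded. Its rescaled Laplacian is $O(r_j)$ on compact sets, so it converges locally uniformly to an entire harmonic function $T$.

Since $\alpha_j=o(r_j^2)$, the rescaled submanifolds $Y_{y_j}$ converge to $L$. Hence $y\in L$, and the rescaled transition maps between the two charts converge to an isometry preserving $L$. Moreover $P_{y_j}-P_{x_j}$ is nonnegative on $Y_{x_j}$ and nonpositive on $Y_{y_j}$. Therefore $T|_L=0$.

The functions $w^{y_j}$ and $w^{x_j}$ are ordered. So the limit of $(w^{y_j}-w^{x_j})/\alpha_j$, namely
$$T+\tilde\kappa\,\tilde q(\cdot-y)-\kappa q,\tag{5.1}$$
does not change sign. Here $\kappa,\tilde\kappa\ge0$ and $\kappa+\tilde\kappa=1$. The function $\tilde q$ has the properties listed for $q$, and the same degree $\lambda$.

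If $m=2$, then (5.1) is entire harmonic, hence constant. Restrict it to $L$. The quadratic terms give $\tilde\kappa\tilde q|_L=\kappa q|_L\neq0$. The linear terms then give $y\in\Pi(q)$.

If $m=3$, then $T$ is odd by the reflection principle. So the even part $U=\tilde\kappa\tilde q(\cdot-y)-\kappa q$ of (5.1) does not change sign. It is harmonic on $\{\xi_4>0\}$. By the Herglotz representation, $U(R\xi)=O(R)$ as $R\to\infty$, for each $\xi$ in this half-space. Dividing by $R^\lambda$ gives $\tilde\kappa\tilde q=\kappa q$, so $\kappa=\frac12$. Dividing by $R^{\lambda-1}$ then gives $\partial_yq=0$. The claim is proved.

Fix $\varepsilon$. For small $\eta$, every $\eta$-piece satisfies the hypothesis of (C1) with $d=m-1$. Otherwise, choose failing centres $x_j$ and radii $r_j$ with $\eta_j\to0$, and extract a limit $q$. Then choose $y_j$ at distance at least $\varepsilon r_j$ from $\Pi(q)$. This contradicts the claim. Letting $\varepsilon\to0$ proves (b).

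(c) Suppose that for $\eta_j\to0$ there are points $x_j$ in $\eta_j$-pieces at which no single $2$-plane works for all small $r$. By Lemma 4.6 each $x_j$ has a unique blow-up, and we may assume that these converge to some $q$. The plane $\Pi(q)$ fails at $x_j$ for some $r_j$ below the threshold. By uniqueness $(v_{x_j})_{r_j}\to q$, which contradicts the claim. So (C2) applies. ∎

The last ingredient is an endpoint form of Sard's theorem; compare [Ba].

**Lemma 5.3.** *If $E\subset\mathbb R^2$ and $\tau:E\to\mathbb R$ satisfies $|\tau(x)-\tau(y)|\le C|x-y|^2$, then $\tau(E)$ is null.*

*Proof.* We may assume that $E$ is compact. Null subsets of $E$ have null image, so it suffices to consider density points.

Let $x$ be a density point and $l$ a positive integer. Any $y\in E$ close enough to $x$ is joined to $x$ by $l$ steps in $E$, each of length at most $3|x-y|/l$. Hence $|\tau(y)-\tau(x)|\le9C|x-y|^2/l$.

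So for any $\eta>0$, all small discs $B$ centred at $x$ satisfy $\operatorname{diam}\tau(E\cap5B)\le\eta|B|$. By the $5r$-covering lemma, the image of the density points has measure $O(\eta)$. ∎

*Proof of Theorem 4.1.* Let $E$ be uniform.

Suppose first that $m\le1$. By Lemma 5.2(a), we may assume that $E$ lies on a Lipschitz curve $\gamma$. The function $\tau\circ\gamma$ is Lipschitz. By Lemma 5.1, $\tau$ is locally $C\eta$-Lipschitz on each $\eta$-piece. As $\eta$ is arbitrary, $(\tau\circ\gamma)'=0$ a.e. on $\gamma^{-1}(E)$. So $\tau(E)$ is null.

If $m\ge2$, Lemmas 4.3 and 4.4 let us subdivide $E$ into sets of the five types below, where $j$ is a positive integer. Lemma 5.2 gives their size. Lemma 5.1 gives $|\tau(x)-\tau(y)|\le C\,d(x,y)^\beta$ for nearby points.

| $m$ | $\lambda$ | size of $E$ | $\beta$ |
|---|---|---|---|
| $2$ | $2$ | dimension $\le1$ | $3/2$ |
| $2$ | $\ge3$ | in a Lipschitz $2$-graph | $2$ |
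| $3$ | $3$ | in a Lipschitz $2$-graph | $2$ |
| $3$ | in $[3+1/j,\,4]$ | dimension $\le2$ | $2+1/j$ |
| $3$ | $\ge4+1/j$ | dimension $\le3$ | $3+1/j$ |

Lemma 5.3 handles the second and third rows. In the other rows, $\dim_H\tau(E)\le\beta^{-1}\dim_HE<1$. ∎

## 6. Proofs of the main theorems

### Proof of Theorem A

The set $S$ is compact and null by Lemma 2.2 and Theorem 4.1. Part 1 is Proposition 3.1.

For part 2, let $\eta\in C_c^\infty(\mathbb R)$ and $\Lambda(z)=\int_{-\infty}^z\eta$. The equation for $\Phi^\epsilon$ gives
$$\partial_t\big[\eta(\Phi_t^\epsilon)(1+\Delta\Phi^\epsilon)\big]=\Delta\big[\Lambda(\Phi^\epsilon_t)\big]+\epsilon\,\eta'(\Phi^\epsilon_t).$$
Integrate this against a smooth function on $X$, between any two times, and let $\epsilon\to0$. This is justified because $\Phi_t^\epsilon$ converges uniformly and $\Delta\Phi^\epsilon(\cdot,t)$ converges weakly-$*$ for each $t$.

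Next let $\eta\downarrow\mathbf 1_S$. Since $S$ is null, $\Lambda\to0$ uniformly. Therefore
$$M=\mathbf 1_S(\Phi_t(\cdot,t))\,(1+\Delta\Phi(\cdot,t))\in L^\infty(X)$$
does not depend on $t$. For a.e. $x$ with $M(x)>0$, we have $\Phi_t(x,t)\in S$ for all rational $t$, hence for all $t$. Since $S$ contains no interval, $\Phi_t(x,\cdot)$ is constant, that is, $x\in A$. Conversely, $\tau_0(A)\subset S$ by the definition of $S$. Evaluating at $t=0$ gives $M=\rho_0\mathbf 1_A$.

For the last assertion, consider a connected open set that misses $\mathcal R$. On it $\Phi_t$ equals a constant $z$, so $\Phi=u_z(x)+zt$. The function $u_z$ is smooth off the closed nowhere dense set $\partial K_0(z)\cup\partial K_1(z)$. So this open set also contains points near which $\Phi$ is smooth. ∎

### Proof of Theorem C

Let $\omega$ be the mollification of $s\mapsto\min(0,s)$ by an even kernel supported in $[-R,R]$. Then $\omega(s)\le\min(0,s)$, with equality for $|s|\ge R$, and $|\omega''|\le C/R$. Fix $R$ large. For small $\sigma$ and every $c\in\mathbb R$,
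$$\phi_0+\sigma^2\omega\big((h-c)/\sigma\big)\in\mathcal H .$$
By Lemma 2.1(b), $u_{\sigma c}$ is within $C\sigma^2$ of its obstacle $\phi_0+\sigma\min(0,h-c)$, and equals it where $|h-c|\ge R\sigma$. It follows that $|\Phi_t-\sigma h|\le R\sigma^2$. After enlarging $\mathcal C$ slightly, it suffices by Proposition 3.1 to prove:

$(*)$ *For small $\sigma$, the level $\sigma c$ is regular for every $c\in\mathcal C$.*

The two contact sets are disjoint by Lemma 2.1(c). Suppose that $\sigma_j\to0$, that $c_j\in\mathcal C$, and that $x_j$ is a singular point of $\partial K_0(\sigma_jc_j)$. The case of $K_1$ is the same. Then $|h(x_j)-c_j|\le R\sigma_j$. Put
$$U_j(\xi)=\sigma_j^{-2}(u_{\sigma_jc_j}-\phi_0)(\exp_{x_j}\sigma_j\xi).$$
These functions are locally bounded and have bounded Laplacians. Along a subsequence, $x_j\to x$ and $U_j\to U$ in $C^1_{loc}(\mathbb R^n)$.

There is a nonconstant affine function $\ell$ such that $\min(0,\ell)-U$ is nonnegative, bounded, and zero outside a slab. Also $\Delta_0U\ge-\rho_0(x)$, with equality where $U<\min(0,\ell)$. These properties determine $U$. Indeed, for two such functions, $(U-U')^+$ is bounded, subharmonic and zero outside a slab, hence zero.

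So $U$ is the one-dimensional solution, in which the corner of $\min(0,\ell)$ is replaced by a tangent parabola. Its contact sets are disjoint half-spaces with regular boundaries. By (O1), the origin lies on $\partial\{U=0\}$. By (O3), $x_j$ is regular for large $j$, a contradiction. ∎

### Proof of Theorem B

Start with a pair $(\tilde\phi_0,\phi_1)$ that has a regular level $z_*$ strictly between the extreme values of $\phi_1-\tilde\phi_0$. Such pairs exist by $(*)$. If $n\le4$, every pair with nonconstant difference qualifies, by Theorem 4.1.

We mark the objects of this pair by tildes. The set $\tilde\Omega_{z_*}$ is nonempty, and it borders both contact sets because $\tilde\theta$ is nonconstant. So it contains a small closed ball $B$, centred at some $x_*$, on which $\tilde w=\tilde\phi_0-\tilde u_{z_*}>0$ is as small as we wish.

*Creating a new contact point.* Let $G>0$ be the Green function of $B$ with pole $x_*$. Let $\chi\geq0$ be a cutoff supported inside $B$ and equal to $1$ near $x_*$. For small $c>0$, the functions
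$$\tilde w-c\chi G\qquad\text{and}\qquad c\,d(\cdot,x_*)^2$$
are strictly subharmonic on $B\setminus\{x_*\}$ and on $B$ respectively, and the second is less than $\tilde w$.

Let $w$ be their regularized maximum, with a small regularization parameter. It is smooth and strictly subharmonic, and $0\le w\le\tilde w$. It vanishes at $x_*$ and equals $\tilde w$ near $\partial B$. Extend $\beta=\tilde w-w\ge0$ by zero, and put $\phi_0=\tilde\phi_0-\beta$. On $B$ we have $1+\Delta\phi_0=\Delta w>0$. So $\phi_0\in\mathcal H$, and $\phi_0$ is uniformly close to $\tilde\phi_0$.

It remains to show that every pair $(\phi_0',\phi_1')$ that is $C^\infty$-close to $(\phi_0,\phi_1)$ has a singular geodesic. From now on $u,\Phi$ belong to $(\phi_0',\phi_1')$, and $\tilde u,\tilde\Phi,\tilde\theta,\tilde\Omega$ belong to $(\phi_0'+\beta,\phi_1')$. By Lemma 2.2, all levels $z$ in a fixed neighbourhood of $z_*$ are regular for the latter pair, with $B\subset\tilde\Omega_z$.

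The function $z\mapsto\min_B(\phi_0'-\tilde u_z)$ is strictly increasing near $z_*$. For the unperturbed pair it vanishes at $z_*$. So for the perturbed pair it vanishes at some $z'$ near $z_*$, and the minimum is attained at an interior point $x'$ of $B$. By Lemma 2.1(b), $u_z\le\tilde u_z$ for all $z$, with equality for $z\ge z'$.

*The effect of the contact point.* For small $\delta>0$, the function $V_\delta=\tilde u_{z'-\delta}-u_{z'-\delta}\ge0$ is superharmonic in $B$. Since $\tilde\theta\ge c>0$ on $B$,
$$V_\delta\ge\tilde u_{z'-\delta}-\phi_0'\ge c\delta-C\,d(\cdot,x')^2 .$$
So $V_\delta\ge c\delta/2$ on a ball about $x'$ of radius comparable to $\sqrt\delta$. Compare $V_\delta$ with the Green function of $B$ with pole $x'$. At each interior point $x$ of $B$, this gives the lower bound $c(x)\delta^{n/2}$ if $n\ge3$, and $c(x)\delta/|\log\delta|$ if $n=2$. In all cases
$$V_\delta(x)\ge c(x)\,\delta^k.\tag{6.1}$$
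In particular $u_z(x)$ is not smooth in $z$ at $z'$.

Put $t'=\tilde\theta(x,z')\in(0,1)$. By Legendre duality, $\Phi(x,t)=\tilde\Phi(x,t)$ for $t\ge t'$. Near $(x,t')$ the function $\tilde\Phi$ is smooth, with $\tilde\Phi_{tt}>0$.

Suppose $\Phi$ were $C^k$ near $(x,t')$. Then $\Phi_{tt}(x,t')>0$ and $(\tilde\Phi-\Phi)(x,t)=o(|t-t'|^k)$. The minimizer $t_\delta$ defining $u_{z'-\delta}(x)$ would satisfy $t_\delta=t'+O(\delta)$. Hence
$$V_\delta(x)\le(\tilde\Phi-\Phi)(x,t_\delta)=o(\delta^k),$$
which contradicts (6.1). So $\Phi$ fails to be $C^k$ near every point of the graph of $\tilde\theta(\cdot,z')$ over the interior of $B$.

Take $\mathcal U$ to be the union of all the neighbourhoods obtained in this way. ∎
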